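\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\adj}{\operatorname{adj}}

\title[Spectral law for non-backtracking matrices]{The limiting spectral law for non-backtracking matrices of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every fixed $d>0$, the empirical eigenvalue distribution of the non-backtracking matrix of the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ converges in probability. The limit is the Brown measure of the non-backtracking operator on the Poisson Galton--Watson tree. Earlier work required $d/\log n\to\infty$. The result extends to locally convergent supercritical graphs with independent edges whose probabilities are comparable to $1/n$, including stochastic block models. No random weights or noise are added. The main estimate is a lower bound on every intermediate singular value of the shifted matrix. We obtain it by conditioning on the graph outside a family of short paths and comparing the log determinant with a clipped singular-value sum.
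\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be an $N\times N$ matrix with eigenvalues $\lambda_j(Y)$ and singular values $s_1(Y)\le\dots\le s_N(Y)$, the latter listed in \emph{increasing} order. We write
\[
\mu_Y=\frac1N\sum_{j}\delta_{\lambda_j(Y)},\qquad \nu_Y=\frac1N\sum_j\delta_{s_j(Y)} .
\]
The non-backtracking matrix of a graph $G$ is indexed by the set $\vec E$ of oriented edges and is given by
\[
B_{(u,v),(x,y)}=\mathbf 1\{v=x,\ y\ne u\}.
\]
Its nonzero eigenvalues are the reciprocals of the poles of the Ihara zeta function \cite{Bass}. It also underlies spectral community detection in sparse networks \cite{Krz}.

For the adjacency matrix of a sparse graph, local convergence of the graph implies convergence of the spectral measure. This fails for $B$, which is not normal. A long path and a long cycle have the same local limit, but $B$ is nilpotent for the path and unitary for the cycle. As in the circular law \cite{TV,BC}, the difficulty lies in the small singular values of $B-z$. For sparse matrices with i.i.d.\ entries it was overcome by Rudelson and Tikhomirov \cite{RT} when the mean degree diverges, and by Sah, Sahasrabudhe and Sawhney \cite{SSS} when it is fixed. Recently He and Huang \cite{HH} proved the oriented Kesten--McKay law for random regular digraphs. Han and Song \cite{HS26} treated general variance profiles under a continuity assumption on the entry law, going beyond the polynomial bandwidths of Han \cite{Han}.

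These results do not apply to $B$. Its entries are zeros and ones determined by an undirected graph, and a single edge affects many of them. For $G(n,d/n)$ with fixed $d>1$, Bordenave, Lelarge and Massouli\'e \cite{BLM} showed that one eigenvalue is close to $d$ and all others have modulus at most $\sqrt d+o(1)$. Saade, Krzakala and Zdeborov\'a \cite{SKZ} predicted the density inside this disk by the cavity method. Wang and Wood \cite{WW} found the limit of the rescaled spectrum when $d/\log n\to\infty$, where the graph is almost regular. For fixed $d>1$ even the existence of a limit has, to our knowledge, remained open. We prove that it exists and identify it.

\subsection{Limiting law for general models}

\begin{definition}[General model]\label{model}
Fix $K\ge2$. The graph $G=G_n$ on $[n]$ has independent edges, with probabilities
\[
\frac1{Kn}\le p_{uv}\le\frac Kn\qquad(u\ne v).
\]
The symmetric matrix $P=(p_{uv})$, with zero diagonal, has largest eigenvalue at least $1+1/K$ for all large $n$. We write $B_n$ for the non-backtracking matrix of $G_n$.
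\end{definition}

We say that $G_n$ \emph{converges locally} to a random rooted tree $(\mathbb T,o)$ if, for each $r$, the empirical law of the radius-$r$ balls of $G_n$ converges in probability to the law of the radius-$r$ ball around $o$.

\begin{example}
The graph $G(n,d/n)$ with $d>1$ satisfies Definition \ref{model} and converges locally to the Poisson$(d)$ Galton--Watson tree. A supercritical stochastic block model with fixed positive block proportions and connection probabilities $a_{ij}/n$, $a_{ij}>0$, is another example. Its local limit is a multitype Poisson Galton--Watson tree. See \cite{Hof}.
\end{example}

To describe the limit, let $B^{[b]}$ be $B$ with the row $(u,v)$ set to zero whenever $\deg v>b$. On any locally finite graph this operator has norm at most $b$. Define a probability measure $\nu_z^{[b]}$ by
\[
\int f\,d\nu_z^{[b]}=\frac1{\E\deg o}\,\E\sum_{v\sim o}\big\langle\delta_{(o,v)},f\big(|B^{[b]}_{\mathbb T}-z|\big)\delta_{(o,v)}\big\rangle .
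\]
By Lemma \ref{bulk}, $\nu_z^{[b]}$ has a limit $\nu_z$ as $b\to\infty$. This is the spectral distribution of $|B_{\mathbb T}-z|$ for the trace associated with $(\mathbb T,o)$ in \cite{AL}. The Brown measure \cite{HaaS} of $B_{\mathbb T}$ is
\begin{equation}\label{brown}
\mu_{\mathbb T}=\frac1{2\pi}\Delta U,\qquad U(z)=\int\log s\,d\nu_z(s).
\end{equation}

\begin{theorem}[Limiting law for the general model]\label{main}
Let $G_n$ satisfy Definition \ref{model} and converge locally to $(\mathbb T,o)$. Then $\mu_{B_n}$ converges weakly in probability to the probability measure $\mu_{\mathbb T}$.
\end{theorem}

\begin{corollary}[Erd\H{o}s--R\'enyi graphs]\label{ER}
For every fixed $d>0$, the empirical eigenvalue distribution of the non-backtracking matrix of $G(n,d/n)$ converges weakly in probability to the Brown measure $\mu_d$ of the non-backtracking operator on the Poisson$(d)$ Galton--Watson tree.
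\end{corollary}

\begin{remark}
For $d\le1$ the limit is $\delta_0$. For $d>1$ it is supported in $\{0\}\cup\{1\le|z|\le\sqrt d\}$, and $\mu_d(\{0\})=1-y^2$, where $y>0$ solves $y=1-e^{-dy}$; see Section \ref{sec4}. We do not obtain a closed formula for $\mu_d$, and we do not prove that its support reaches the circle $|z|=\sqrt d$.
\end{remark}

\subsection{Intermediate singular values}

For an invertible matrix $Y$ put
\[
\Sigma_k(Y)=\sum_{j\le k}\log^+\frac1{s_j(Y)} .
\]
The estimate behind Theorem \ref{main} does not require local convergence.

\begin{theorem}[Small singular values]\label{small}
Let $G_n$ satisfy Definition \ref{model}. Let $\zeta$ be uniform on a fixed disk and independent of $G_n$. For every $\delta>0$ there are $\alpha>0$ and $C<\infty$ such that, for all large $n$, with probability at least $1-\delta$,
\[
\Sigma_k(B_n-\zeta)\le Cn\,(k/n)^{\alpha}\qquad\text{for all }1\le k\le|\vec E| .
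\]
In particular, $s_k(B_n-\zeta)\ge\exp(-C(n/k)^{1-\alpha})$ for all these $k$.
\end{theorem}

\subsection{Main ideas and outline}

Our argument parallels two ideas in Han \cite{Han}. The first is to split the log determinant at an intermediate singular value. The upper part is compared with a limiting operator, and for the lower part a stretched-exponential least singular value bound suffices if few singular values are that small. The second appears in the proof of the product circular law there. One conditions on all but a small independent part of the randomness, and compares the shifted log determinant with a clipped singular-value statistic of what has been fixed.

In \cite{Han} the remaining randomness is a matrix with a density. A graph contains no such part, and we use short paths instead. We call them \emph{handles}. A handle is attached by two edges to two random vertices. Pendant trees do not affect the nonzero spectrum of $B$, so moving one attaching edge along the handle changes its effective length at no cost in probability. After normalization, each minor is a quadratic polynomial in $z^{\ell}$, where $\ell$ is this length. Hence at most two of the $L$ possible lengths can make the minor much smaller. On the other hand, approximate null vectors are spread over a positive fraction of the vertices. A new handle therefore removes a small singular value with probability bounded below independently of $L$.

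We convert these two facts into a determinant bound through a random walk on the number of clipped singular values. This device, and the use of unique-neighbour expansion to spread null vectors, come from Sah, Sahasrabudhe and Sawhney \cite{SSS}. Our model has neither independent rows nor a rotation-invariant limit. The handles supply the missing anticoncentration, and a Diophantine property of almost every $z$ excludes null vectors on small sets. One further issue is that deleting the handles might itself lower the clipped sum substantially. We exclude this by restoring the handles in dyadic batches. By concavity, each batch recovers a fixed fraction of the deficit.

Section \ref{sec2} lists the auxiliary facts and states the spreading theorem. Section \ref{sec3} proves Theorem \ref{small}, and Section \ref{sec4} deduces the limiting law. Section \ref{sec5} proves the spreading theorem.

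\section{A list of auxiliary results}\label{sec2}

Throughout, $n$ is large and $h(x)=\log(en/x)$ for $0<x\le n$. The function $xh(x)$ is increasing.

\subsection{The Ihara--Bass matrix}

For a graph $H$ with adjacency matrix $A$ and diagonal degree matrix $D$, set
\[
M_H(z)=(z^2-1)I-zA+D .
\]
This matrix is complex symmetric. Each principal minor of order $r$ is a monic integer polynomial in $z$ of degree $2r$.

Let $J$ be the edge-reversal operator and $\mathsf S_{v,(x,y)}=\mathbf 1\{v=x\}$. Then $B=J\mathsf S^T\mathsf S-J$, $\mathsf S\mathsf S^T=D$ and $\mathsf SJ\mathsf S^T=A$. Since $(z+J)^{-1}=(z-J)/(z^2-1)$, the Woodbury identity gives the resolvent form of the Ihara--Bass formula:
\begin{equation}\label{IB}
(z-B)^{-1}=(z+J)^{-1}+(z^2-1)(z+J)^{-1}J\,\mathsf S^TM_H(z)^{-1}\mathsf S\,(z+J)^{-1}.
\end{equation}
It holds whenever $z\neq\pm1$ and $M_H(z)$ is invertible.

We use two classical facts \cite{HJ,HJ2}. \emph{Takagi's factorization}: a complex symmetric matrix $M$ has an orthonormal basis $(x_j)$ with $Mx_j=s_j(M)\overline{x_j}$. \emph{Horn's inequality}: the product of the $k$ largest singular values is submultiplicative.

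\subsection{Clipped log determinants}

For an $n\times n$ matrix $Y$ let
\[
\Phi_j(Y)=\prod_{i>j}s_i(Y)=\|\wedge^{n-j}Y\|,\qquad F_k(Y)=\max_{0\le j\le\min(k,n)}\log\Phi_j(Y).
\]
If $Y$ is invertible, then $F_k(Y)=\log|\det Y|+\Sigma_{\min(k,n)}(Y)$. In that case $k\mapsto F_k(Y)$ is nondecreasing and concave on the nonnegative integers.

\begin{lemma}\label{pert}
\begin{enumerate}
\item If $E$ has rank at most one, then $F_k(Y+E)\le F_{k+1}(Y)+\log(1+\|E\|)$.
\item If $\Gamma$ is the direct sum of an invertible $r\times r$ block and an identity matrix, then multiplying $Y$ by $\Gamma$ on either side changes $F_k$ by at most $r\log\max(\|\Gamma\|,\|\Gamma^{-1}\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\det(Y'+xy^*)=\det Y'+y^*\adj(Y')x$ to the $(n-j)\times(n-j)$ compressions $Y'$ of $Y$. This gives $\Phi_j(Y+E)\le\Phi_j(Y)+\|E\|\Phi_{j+1}(Y)$, and hence (1). For (2), every exterior power of $\Gamma^{\pm1}$ has norm at most $\max(1,\|\Gamma^{\pm1}\|)^r$.
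\end{proof}

\subsection{Generic shifts}

Let $\mathcal P_R$ be the set of monic integer polynomials of degree at most $2R$ with coefficients bounded by $(2R+2)^R$. For $\Lambda\ge2$, let $\Omega_\Lambda$ be the set of $z$ such that $\Lambda^{-1}\le|z|\le\Lambda$, $||z|-1|\ge\Lambda^{-1}$ and
\begin{equation}\label{dioph}
|f(z)|\ge e^{-\Lambda R^4}\qquad\text{for all integers }R\ge1\text{ and all }f\in\mathcal P_R .
\end{equation}
For $z\in\Omega_\Lambda$, the matrix $M_H(z)$ is invertible for every finite graph $H$.

\begin{lemma}\label{generic}
The sets $\Omega_\Lambda$ increase to a set of full Lebesgue measure.
\end{lemma}

\begin{proof}
The polynomials in $\mathcal P_R$ have at most $e^{cR^3}$ roots in total, with $c$ absolute. The disks of radius $e^{-cR^3}$ around these roots have total area at most $\pi e^{-cR^3}$. By Borel--Cantelli, almost every $z$ avoids these disks for all large $R$, and then $|f(z)|\ge e^{-2cR^4}$ on $\mathcal P_R$. For transcendental $z$, the finitely many remaining $R$ are covered by increasing $\Lambda$.
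\end{proof}

\subsection{Spreading of approximate null vectors}

For $q>0$ write
\[
W=\{1,\dots,\lfloor qn/2\rfloor\},\qquad V'=[n]\setminus W .
\]

\begin{theorem}\label{spread}
There are $q\in(0,1/10)$ and $C_0$, depending only on $K$, and an event $\mathcal G$ of probability $1-o(1)$ on which the following hold.
\begin{enumerate}
\item $|\vec E|\ge n/(2K)$, and $\sum_{v\in S}\deg v\le C_0|S|h(|S|)$ for every nonempty $S\subset[n]$.
\item Let $z\in\Omega_\Lambda$ and $\theta_k=\exp(-C_1h(k)^{28})$, where $C_1=C_1(K,\Lambda)$. Every graph $H$ on $[n]$ with $G[V']\subset H\subset G$ has the following property. If $1\le k\le n$ and $X$ is an $n\times k$ matrix with orthonormal columns and $\|M_H(z)X\|\le\theta_k$, then at least $qn$ rows of $X$ have norm at least $\theta_k$.
\end{enumerate}
\end{theorem}

We call a graph with the property in (2) \emph{spreading}. By (1), on $\mathcal G$ the $j$-th largest degree is at most $C_0h(j)$. In particular,
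\begin{equation}\label{deg2}
\|B_n\|_{\rm HS}^2\le\sum_v(\deg v)^2\le C_Kn .
\end{equation}

\section{Random handles and small singular values}\label{sec3}

Fix $\Lambda$, a point $z\in\Omega_\Lambda$, and an integer $L\ge4$. Constants $C$ in this section may depend on $K$, $\Lambda$ and $L$, and may change from line to line. We put $q_0=q^2/8$, which depends only on $K$.

\subsection{Exposing the graph}

\begin{lemma}\label{handles}
There are $\gamma=\gamma(K,L)>0$ and a deterministic power of two $k_*\ge\gamma n$ with the following property, where $m=4Lk_*$. On an enlarged probability space there are a $\sigma$-field $\mathcal F_0$, an $\mathcal F_0$-measurable graph $G_0$ on $[n]$, and an event $\mathcal E\in\mathcal F_0$ of probability $1-o(1)$ on which:
\begin{enumerate}
\item $G_0$ has $m$ distinguished components inside $W$, each a path $w^t_0w^t_1\cdots w^t_L$, $1\le t\le m$;
\item $G$ is obtained from $G_0$ by adding the edges $u_tw^t_0$ and $v_tw^t_{\ell_t}$ for $1\le t\le m$;
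\item given $\mathcal F_0$, the triples $(u_t,v_t,\ell_t)$ are independent and uniform on $V'\times V'\times[L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expected number of components of $G[W]$ that are paths on $L+1$ vertices is at least
\[
\tfrac12(|W|-L)^{L+1}(Kn)^{-L}(1-K/n)^{(L+1)n}\ge cn,\qquad c=c(K,L)>0 .
\]
Changing one edge changes this number by at most two. Its variance is therefore $O(n)$ by the Efron--Stein inequality, and with probability $1-o(1)$ there are at least $cn/2$ such paths.

Condition on $G[W]$ and orient each of these paths. The sets of edges joining the different paths to $V'$ are independent of each other and of all other edges. For a path $w_0\cdots w_L$ and a triple $(u,v,\ell)$, this set equals $\{uw_0,vw_\ell\}$ with probability at least $(Kn)^{-2}(1-K/n)^{(L+1)n}$. Distinct triples give distinct sets. So the law of this set is a mixture that gives a fixed weight $c'(K,L)>0$ to the law induced by a uniform triple.

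Realize each mixture with an independent coin. With probability $1-o(1)$, at least $cc'n/4$ coins select the uniform part. Let $k_*$ be the largest power of two with $4Lk_*\le cc'n/4$, and distinguish the first $m$ selected paths. Let $\mathcal F_0$ reveal the coins and all edges except those joining the distinguished paths to $V'$. The revealed edges form $G_0$. If too few paths are selected, put $G_0=G$.
\end{proof}

From now on we work on $\mathcal E$. Let $G_t$ be $G_0$ with the first $t$ handles attached. Let $\mathcal F_t$ be generated by $\mathcal F_0$ and the first $t$ triples, and put $M_t=M_{G_t}(z)$. Then $G_m=G$, and on $\mathcal G$ every $G_t$ is spreading.

\subsection{Attaching one handle}

For $u,v\in V'$ and $\ell\in[L]$, put $\omega=z^{\ell+2}$ and $a_\pm=e_u\pm e_v$. Define
\begin{equation}\label{E}
\begin{aligned}
E(u,v,\ell)&=\frac{z^2-1}{\omega^2-1}\Big(e_ue_u^T+e_ve_v^T-\omega(e_ue_v^T+e_ve_u^T)\Big)\\
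&=\frac{z^2-1}2\Big(\frac{a_-a_-^T}{\omega-1}-\frac{a_+a_+^T}{\omega+1}\Big).
\end{aligned}
\end{equation}

\begin{lemma}\label{schur}
For all $k\geq0$, $\ |F_k(M_{t+1})-F_k(M_t+E(u_{t+1},v_{t+1},\ell_{t+1}))|\le C$.
\end{lemma}

\begin{proof}
Drop the index $t+1$. We have $M_t=M^\circ\oplus Q_0$, where $Q_0$ is the block of the unattached path. Let $Q_\ell$ be the corresponding block of $M_{t+1}$. We compute the Schur complement of $Q_\ell$.

Eliminating a leaf contributes a factor $z^2$ to the determinant and subtracts one from the diagonal entry of its neighbour. It thus has the same effect on the remaining matrix as deleting the leaf from the graph. In particular $\det Q_0=(z^2-1)z^{2L}$. After eliminating $w_L,\dots,w_{\ell+1}$ from $Q_\ell$, we are left with a tridiagonal block of size $\ell+1$, with diagonal entries $z^2+1$ and off-diagonal entries $-z$. Its determinant is $(\omega^2-1)/(z^2-1)$. The diagonal and off-diagonal corner entries of its inverse are
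\[
\frac{z^{2\ell+2}-1}{\omega^2-1}\qquad\text{and}\qquad\frac{z^\ell(z^2-1)}{\omega^2-1}.
\]
The two new edges also add $e_ue_u^T+e_ve_v^T$ to $M^\circ$. Hence the Schur complement is $M^\circ+E(u,v,\ell)$, also when $u=v$.

It follows that $M_{t+1}=\Gamma(M_t+E)(I\oplus Q_0^{-1}Q_\ell)\Gamma^T$ with $\Gamma$ block unitriangular. The three factors other than $M_t+E$ equal the identity outside $L+3$ coordinates. They and their inverses have norm at most $C$. Apply Lemma \ref{pert}(2).
\end{proof}

\begin{lemma}\label{quad}
Let $M$ be complex symmetric, let $Y$ be an $n\times r$ matrix with orthonormal columns, and put $M'=Y^TMY$. For fixed $u,v$ and all but at most two $\ell\in[L]$,
\[
\Phi_{n-r}(M+E(u,v,\ell))\ge C^{-1}\max\big\{|\det M'|,\ |(Y\adj(M')Y^T)_{uv}|\big\}.
\]
\end{lemma}

\begin{proof}
A determinant is affine in the coefficient of each rank-one perturbation. By the second expression in \eqref{E},
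\[
f(\omega)=(\omega^2-1)\det\big(Y^T(M+E)Y\big)
\]
is therefore a polynomial in $\omega$ of degree at most two. Its $\omega^2$ coefficient is $\det M'$. With $T=Y\adj(M')Y^T$, which is symmetric, its $\omega$ coefficient is
\[
\tfrac12(z^2-1)\big(a_-^TTa_--a_+^TTa_+\big)=-2(z^2-1)T_{uv}.
\]
The points $z^{\ell+2}$ are bounded by $C$ and are $C^{-1}$-separated. By Lagrange interpolation, among any three of them there is one where $|f|$ is at least $C^{-1}$ times the largest coefficient. Finally, $|\det(Y^T(M+E)Y)|\le\Phi_{n-r}(M+E)$.
\end{proof}

\begin{proposition}\label{step}
Let $0\le t<m$ and $k\ge0$.
\begin{enumerate}
\item[(a)] Always $F_{k+2}(M_{t+1})\ge F_k(M_t)-C$ and $F_{k+2}(M_t)\ge F_k(M_{t+1})-C$.
\item[(b)] Given $\mathcal F_t$, with probability at least $1-2/L$,
\[
F_k(M_{t+1})\ge F_k(M_t)-C .
\]
\item[(c)] If $G_t$ is spreading and $1\le k\le n$, then given $\mathcal F_t$, with probability at least $q_0$,
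\[
F_{k-1}(M_{t+1})\ge F_k(M_t)-C\sqrt{n/k}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{schur} we may replace $M_{t+1}$ by $M+E$, where $M=M_t$. Part (a) follows from Lemma \ref{pert}(1) and \eqref{E}. Write $s_j=s_j(M)$, and let $(x_j)$ be a Takagi basis, so that $x_i^TMx_j=s_j\delta_{ij}$.

For (b), choose $j\le k$ with $F_k(M)=\log\Phi_j(M)$. If $j=n$ there is nothing to prove. Otherwise apply Lemma \ref{quad} with $Y=[x_{j+1},\dots,x_n]$, for which $\det M'=\Phi_j(M)$.

For (c), let $k'=\max(1,\lfloor k/2\rfloor)$ and $\theta=\theta_{k'}$, so that $\log(1/\theta)\le C\sqrt{n/k}$. If $s_k\ge\theta^2$, then $F_{k-1}(M)\ge F_k(M)-2\log(1/\theta)$, and (b) with index $k-1$ gives the claim. So assume $s_k<\theta^2$, in which case $F_k(M)=\log\Phi_k(M)$. We will find at least $(qn/2)^2$ pairs $(u,v)\in V'\times V'$, each with an $n\times(n-k+1)$ matrix $Y$ as in Lemma \ref{quad}, such that
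\begin{equation}\label{goal}
|(Y\adj(M')Y^T)_{uv}|\ge\tfrac12\theta^2\,\Phi_k(M).
\end{equation}
That lemma then gives (c), with probability at least $(q/2)^2(1-2/L)\ge q_0$.

\emph{The case $k\ge2$.} For $i\le k'$ choose a unit vector $y_i$ in the span of $x_{2i-1}$ and $x_{2i}$ with $y_i^TMy_i=0$. The matrix $X=[y_1,\dots,y_{k'}]$ has orthonormal columns, $X^TMX=0$, and $\|MX\|\le s_k\le\theta$. Since $G_t$ is spreading, at least $qn/2$ vertices $u\in V'$ have a row with $\|X_u\|\ge\theta$.

Let $u,v$ be two such vertices. For any two unit vectors there is a third whose inner product with each has modulus at least $1/\sqrt2$: align their phases and normalize their sum. Hence the range of $X$ contains a unit vector $x$ with $|x(u)x(v)|\ge\theta^2/2$. Take $Y=[x,x_{k+1},\dots,x_n]$. Then $M'=\operatorname{diag}(0,s_{k+1},\dots,s_n)$, so $Y\adj(M')Y^T=\Phi_k(M)xx^T$. This proves \eqref{goal}.

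\emph{The case $k=1$.} Take $Y=I$. Then $|\adj(M)_{uv}|=\Phi_1(M)|N_{uv}|$, where
\[
N=s_1M^{-1}=\sum_j\frac{s_1}{s_j}\,x_jx_j^T .
\]
Spreading, applied to $x_1$, gives at least $qn/2$ vertices $v\in V'$ with $|x_1(v)|\ge\theta$. For each of them, $\|Ne_v\|\ge\theta$ and $\|MNe_v\|=s_1\le\theta^2$. Spreading, applied to $Ne_v/\|Ne_v\|$, gives at least $qn/2$ vertices $u\in V'$ with $|N_{uv}|\ge\theta^2$. This proves \eqref{goal}.
\end{proof}

\subsection{Attaching many handles}

\begin{proposition}\label{block}
Suppose $L\ge L_0(K)$. Let $0\le t_0<t_1\le m$, $r=t_1-t_0$ and $k\ge0$. The probability that $\mathcal G\cap\mathcal E$ occurs and
\[
F_k(M_{t_1})<F_{\lfloor r/L\rfloor}(M_{t_0})-C\sqrt{nr}
\]
is at most $80e^{-k}/(q_0L)$.
\end{proposition}

\begin{proof}
Define an adapted integer process by $k_{t_0}=\lfloor r/L\rfloor$ and $k_{t+1}=k_t+\xi_t$, with the following rule.
\begin{itemize}
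\item If $k_t>(t_1-t)/L$ and the inequality in Proposition \ref{step}(c) holds with index $k_t$, set $\xi_t=-1$.
\item Otherwise, if the inequality in (b) holds with index $k_t$, set $\xi_t=0$.
\item In all remaining cases set $\xi_t=2$.
\end{itemize}
Note that $0\le k_t\le3m\le n$. In each case, using (a) for the last one,
\[
F_{k_{t+1}}(M_{t+1})\ge F_{k_t}(M_t)-C\sqrt{n/(t_1-t)} .
\]
These losses sum to at most $C\sqrt{nr}$. It therefore suffices to bound the probability that $k_{t_1}>k$.

Put $y_t=(k_t-(t_1-t)/L)_+$ and $b_t=e^{y_t}-1$. Then $b_{t_0}=0$ and $y_{t+1}\le(y_t+\xi_t)_++1/L$. The quantity $e^{(y_t+\xi_t)_+}-1$ is at most $b_t/e$, $b_t$ or $e^2(b_t+1)$ according as $\xi_t=-1$, $0$ or $2$. Given $\mathcal F_t$, the last case has probability at most $2/L$. If $b_t>0$ and $G_t$ is spreading, the first has probability at least $q_0$. So whenever $G_t$ is spreading and $L\geq L_0(K)$,
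\[
\E[b_{t+1}\mid\mathcal F_t]\le e^{1/L}-1+e^{1/L}\Big[\Big(1-\frac{q_0}2+\frac{15}L\Big)b_t+\frac{15}L\Big]\le\Big(1-\frac{q_0}4\Big)b_t+\frac{20}L .
\]
Let $I_t$ be the indicator that $\mathcal E$ occurs and $G_s$ is spreading for all $t_0\le s<t$. Then $I_{t+1}$ is $\mathcal F_t$-measurable and $I_{t+1}\le I_t$. Induction gives $\E[I_tb_t]\le80/(q_0L)$. Finally, $y_{t_1}=k_{t_1}$, and $I_{t_1}=1$ on $\mathcal G\cap\mathcal E$. The result follows from Markov's inequality and $e^{k+1}-1\ge e^k$.
\end{proof}

\subsection{Dyadic comparison}

\begin{proposition}\label{dyadic}
Suppose $L\ge L_0(K)$. Put $\alpha=1/(9L)$ and $\Xi(z)=n^{-1}\log^+(1/|\det M_{G_0}(z)|)$. With probability at least $1-160/(q_0L)-o(1)$, uniformly in $z\in\Omega_\Lambda$,
\[
\Sigma_k(M_G(z))\le C(1+\Xi(z))\,n(k/n)^\alpha\qquad\text{for all }1\le k\le n .
\]
\end{proposition}

\begin{proof}
For $k\in\{1,2,4,\dots,k_*\}$ let $N_k=M_{m-4Lk}$ and $f(k)=F_k(N_k)$. Also put $f(1/2)=F_0(M_m)=\log|\det M_m|$.

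For $k\ge2$, passing from $N_k$ to $N_{k/2}$ attaches $2Lk$ handles. Passing from $N_1$ to $M_m$ attaches $4L$ handles. Apply Proposition \ref{block} to these blocks, with final indices $k/2$ and $0$ respectively. Since $1+\sum_{i\ge0}e^{-2^i}<2$, the following holds on $\mathcal G\cap\mathcal E$ outside an event of probability $160/(q_0L)$:
\begin{equation}\label{rec}
f(k/2)\ge F_{2k}(N_k)-C\sqrt{nk}\qquad(k=1,2,4,\dots,k_*).
\end{equation}
The rest of the argument is deterministic.

First, $F_{2k}(N_k)\ge f(k)$. Summing \eqref{rec} over the scales up to $k$ gives
\begin{equation}\label{first}
\log|\det M_m|\ge f(k)-C\sqrt{nk}.
\end{equation}

Second, $2k=(1-\alpha)k+\alpha(k+9Lk)$. By concavity, and then by $4Lk$ applications of Proposition \ref{step}(a),
\[
F_{2k}(N_k)\ge(1-\alpha)f(k)+\alpha F_{k+9Lk}(N_k)\ge(1-\alpha)f(k)+\alpha F_k(M_m)-Ck .
\]
Let $g(k)=(F_k(M_m)-f(k))_+$. Since $F_{k/2}(M_m)\le F_k(M_m)$, inequality \eqref{rec} yields
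\[
g(k/2)\le(1-\alpha)g(k)+C\sqrt{nk}\qquad(k\ge2).
\]
We have $1-\alpha\le2^{-\alpha}$ and $\alpha<1/4$. Iterating, with $k'$ running over powers of two,
\[
g(k)\le\Big(\frac k{k_*}\Big)^\alpha g(k_*)+C\sum_{2k\le k'\le k_*}\Big(\frac{k}{k'}\Big)^\alpha\sqrt{nk'}\le C\Big(\frac kn\Big)^\alpha\big(g(k_*)+n\big).
\]
On $\mathcal G$, the sum of the absolute values of the entries of $M_m$ is at most $Cn$. Hence $F_{k_*}(M_m)\le\sum_js_j(M_m)\le Cn$. Also $f(k_*)\ge\log|\det M_0|\ge-n\Xi(z)$. Thus $g(k_*)\le Cn(1+\Xi(z))$.

By \eqref{first},
\[
\Sigma_k(M_m)=F_k(M_m)-\log|\det M_m|\le g(k)+C\sqrt{nk}.
\]
This proves the claim for dyadic $k\le k_*$. The other values follow from monotonicity and concavity of $\Sigma_k$, because $k_*\ge\gamma n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Choose $L\ge L_0$ with $160/(q_0L)\le\delta/4$. By Lemma \ref{generic}, choose $\Lambda$ with $\Pp(\zeta\notin\Omega_\Lambda)\le\delta/4$. The graph $G_0$ does not depend on $z$, and $\det M_{G_0}$ is monic of degree $2n$. Since $\int_\C\log^+(1/|z|)\,dz=\pi/2$, we have $\int_\C\Xi(z)\,dz\le\pi$. So $\Xi(\zeta)$ is bounded by a constant outside an event of probability $\delta/4$. Proposition \ref{dyadic} now gives, with probability at least $1-\delta$, that $\mathcal G$ occurs, $\zeta\in\Omega_\Lambda$, and $\Sigma_k(M_G(\zeta))\le Cn(k/n)^\alpha$ for all $k\le n$.

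The squared nonzero singular values of $\mathsf S$ are the nonzero degrees. For $k\le\min(n,|\vec E|)$, formula \eqref{IB} and Horn's inequality therefore give
\[
\Sigma_k(B_n-\zeta)\le Ck+\sum_{j\le k}\log^+(C_0h(j))+\Sigma_k(M_G(\zeta))\le Cn(k/n)^\alpha .
\]
The range $n<k\le|\vec E|\le C_0n$ follows by concavity. The last assertion holds because $k\log^+(1/s_k)\le\Sigma_k$.
\end{proof}

\section{Limiting law for general profiles}\label{sec4}

In this section $G_n$ converges locally to $(\mathbb T,o)$.

\begin{lemma}\label{bulk}
For every $z\in\C$, the weak limit $\nu_z=\lim_{b\to\infty}\nu_z^{[b]}$ exists, and $\nu_{B_n-z}\to\nu_z$ weakly in probability.
\end{lemma}

\begin{proof}
By \eqref{deg2}, the empirical degree distribution is uniformly integrable on $\mathcal G$. Hence $|\vec E|/n\to\E\deg o>0$ in probability.

Fix $b$ and $j$. The quantity $n^{-1}\operatorname{Tr}|B_n^{[b]}-z|^{2j}$ is the average over $v$ of a function of a fixed-radius ball around $v$. This function is bounded by a constant times $\deg v$. Local convergence and the method of moments give $\nu_{B_n^{[b]}-z}\to\nu_z^{[b]}$ in probability.

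On $\mathcal G$, the rank of $B_n-B_n^{[b]}$ is at most $\sum_v\deg v\,\mathbf 1\{\deg v>b\}\le C_Kn/b$. By interlacing, the two singular-value distributions are within $O_K(1/b)$ in Kolmogorov distance. So $(\nu_z^{[b]})_b$ is Cauchy in the L\'evy metric, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a disk $\mathcal D$ and let $\zeta$ be uniform on it, independent of $G_n$. For $0<\eta<1$ put
\[
u_n(z)=\int\log|z-w|\,d\mu_{B_n}(w)=\int\log s\,d\nu_{B_n-z}(s),
\]
\[
u_{n,\eta}(z)=\int\log\max(s,\eta)\,d\nu_{B_n-z}(s),\qquad U_\eta(z)=\int\log\max(s,\eta)\,d\nu_z(s).
\]
On $\mathcal G$, the second moments of $\nu_{B_n-z}$ are bounded uniformly for $z\in\mathcal D$, by \eqref{deg2}. Lemma \ref{bulk} then gives $u_{n,\eta}(\zeta)\to U_\eta(\zeta)$ in probability, and shows that $U_\eta$ is bounded above on $\mathcal D$ uniformly in $\eta$. The negative part of $u_{n,\eta}$ has integral at most $\pi/2$, because $u_{n,\eta}\ge u_n$. The same bound passes to $U_\eta$. As $U_\eta\downarrow U$, we obtain $U\in L^1(\mathcal D)$.

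Fix $\delta>0$ and work on $\mathcal G$ and on the event of Theorem \ref{small}. Let $\kappa>0$ be small and $k=\lceil\kappa n\rceil$. If $\eta\le\exp(-C\kappa^{\alpha-1})$, then $s_k(B_n-\zeta)\ge\eta$. Only the smallest $k$ singular values can then be clipped, so
\[
0\le u_{n,\eta}(\zeta)-u_n(\zeta)\le\frac{\Sigma_k(B_n-\zeta)}{|\vec E|}\le C'\kappa^\alpha .
\]
Let $n\to\infty$, $\eta\to0$, $\kappa\to0$ and $\delta\to0$, in this order. It follows that $u_n(\zeta)\to U(\zeta)$ in probability.

By Schur's inequality and \eqref{deg2}, $\int|w|^2d\mu_{B_n}$ is bounded on $\mathcal G$. By Jensen's inequality, so is $\int_{\mathcal D}u_n^2$. Uniform integrability now gives $\E[\mathbf 1_{\mathcal G}\|u_n-U\|_{L^1(\mathcal D)}]\to0$. Since $\mathcal D$ was arbitrary, every smooth compactly supported $\varphi$ satisfies
\[
\int\varphi\,d\mu_{B_n}=\frac1{2\pi}\int u_n\,\Delta\varphi\ \longrightarrow\ \frac1{2\pi}\int U\Delta\varphi\qquad\text{in probability}.
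\]
The second-moment bound gives tightness. Hence \eqref{brown} is a probability measure and is the weak limit in probability of $\mu_{B_n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ER}]
For $d>1$ this is a case of Theorem \ref{main}. For any finite graph, the nonzero eigenvalues of $B$ are those of the $2$-core. On the $2$-core, $BJ$ is a direct sum of blocks $\mathbf 1\mathbf 1^T-I$ of size at least two, so all eigenvalues of $B$ there have modulus at least one. The fraction of edges of $G(n,d/n)$ in the $2$-core tends to $y^2$, where $y$ is the survival probability of the Poisson$(d)$ tree \cite{JL}. For $d\le1$ we have $y=0$, and the limit is $\delta_0$. This is also the Brown measure, since the tree is finite and $B_{\mathbb T}$ is nilpotent.
\end{proof}

For $d>1$, the same facts show that $\mu_d(\{0\})=1-y^2$ and that $\mu_d$ gives no mass to $\{0<|z|<1\}$. The outer bound $\sqrt d$ on the support follows from \cite{BLM}.

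\section{Spreading of approximate null vectors}\label{sec5}

It remains to prove Theorem \ref{spread}. We first collect the properties of $G$ that we need. The third is an inhomogeneous version of the expansion estimates for connected sets in \cite{FR,BKW}. It is the only place where supercriticality is used. We write $e(S)$ for the number of edges of $G$ inside $S$, and $e(S,T)$ for the number between disjoint sets $S$ and $T$.

\begin{lemma}\label{graph}
There are $C_0$ and $\beta\in(0,1)$, depending only on $K$, such that for every sufficiently small fixed $q>0$ the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(G1)] The conclusions of Theorem \ref{spread}(1) hold.
\item[(G2)] Every $S$ with $1\le|S|\le2qn$ has $e(S)<(1+\beta/16)|S|$.
\item[(G3)] If $1\le s=|S|\le qn$ and $G[S]$ has at most $s/h(s)^2$ components, then
\[
b(S):=e(S\cap V',V'\setminus S)\ge\beta s .
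\]
\end{enumerate}
\end{lemma}

\begin{proof}
(G1). The lower bound on $|\vec E|$ follows from Chebyshev's inequality. The number of edges meeting a given $s$-set is dominated by $\operatorname{Bin}(sn,K/n)$. By the exponential Markov inequality, it exceeds $(2K+2)sh(s)$ with probability at most $e^{-2sh(s)}$. There are at most $e^{sh(s)}$ such sets, and $\sum_se^{-sh(s)}=o(1)$. Take $C_0=4K+4$.

(G2). Put $\beta'=\beta/16$, where $\beta$ is chosen below independently of $q$. The probability that some $s$-set violates (G2) is at most
\[
(en/s)^s(eKs/n)^{(1+\beta')s}=\big(e(eK)^{1+\beta'}(s/n)^{\beta'}\big)^s .
\]
For small $q$, the sum over $s\le2qn$ is $o(1)$.

(G3). Let $P\phi=\rho\phi$ be the Perron eigenvector, with $\max_v\phi_v=1$, and let $\sigma=\sum_v\phi_v$. We have $1\le\rho\le K\sigma/n$ and $\rho\phi_v\ge(\sigma-1)/(Kn)$. So $\phi_v\ge1/(2K^2)$ for every $v$. Put $x_v=\phi_v/(2K)$ and $\beta_0=1/(24K^4)$. Using $\rho\ge1+1/K$ and $\log(1-x)\ge-x-x^2$ for $0\le x\le1/2$, we get
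\begin{equation}\label{super}
\exp(-\rho x_v+3\beta_0)\le1-x_v .
\end{equation}

Let $d_v=\sum_up_{uv}\le K$. Choose $a\geq1$ with $Ke^{-a}\le\beta_0/2$, and put $\beta=\beta_0/(4a)$. Define vertex weights by $\kappa_v=e^{-d_v+2\beta_0}$ on $V'$ and $\kappa_v=e^{\beta_0}$ on $W$. For $|S|=s\le qn$ and small $q$,
\begin{equation}\label{laplace}
\E e^{-ab(S)}\le\prod_{v\in S\cap V'}\exp\big(-(1-e^{-a})(d_v-2Kq)\big)\le e^{-\beta_0s}\prod_{v\in S}\kappa_v .
\end{equation}

Give each forest in the complete graph the weight $\prod_ep_e\prod_v\kappa_v$, the products being over its edges and its vertices. Put $y_v=1-x_v$ on $V'$ and $y_v=e^{K+1}$ on $W$. If $Kqe^{K+1}\le\beta_0$, then $\sum_up_{uv}y_u\le d_v-\rho x_v+\beta_0$. By \eqref{super},
\[
\kappa_v\exp\Big(\sum_up_{uv}y_u\Big)\le y_v\qquad\text{for every }v .
\]
A tree rooted at $v$ consists of $v$ together with at most one rooted subtree at each other vertex $u$, joined to $v$ by an edge. Induction on the height therefore shows that the trees containing $v$ have total weight at most $y_v$. Consequently, forests with $j$ components have total weight at most $(e^{K+1}n)^j/j!$.

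If $S$ violates (G3), then $G[S]$ contains a spanning forest with at most $s/h(s)^2$ components. The presence of a given such forest is independent of $b(S)$. By \eqref{laplace}, the probability that some $s$-set violates (G3) is at most
\[
e^{(a\beta-\beta_0)s}\sum_{1\le j\le s/h(s)^2}\frac{(e^{K+1}n)^j}{j!}\le e^{-3\beta_0s/4}\Big(\frac{e^{K+2}n\,h(s)^2}s\Big)^{s/h(s)^2}\le e^{-\beta_0s/2}.
\]
The last step holds for small $q$, since $h(s)\ge\log(e/q)$. A violation requires $s\ge h(s)^2$, which forces $s\ge\frac14\log^2n$. The sum over these $s$ is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spread}]
Fix $q<1/10$ small enough for Lemma \ref{graph} and such that $\log^2(e/q)\ge8/\beta$. Let $\mathcal G$ be the event of that lemma. Only (2) needs proof. Fix $z,H,k,X$ as in the statement, and write $M=M_H(z)$. Degrees and neighbours refer to $H$. Put
\[
\lambda=h(k/2),\qquad R=\lceil R_0\lambda^4\rceil,\qquad j_*=\lceil2R\lambda\rceil,\qquad\tau_j=\sqrt{\frac k{2n}}\;e^{-jR^5},
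\]
where $R_0=R_0(K,\Lambda)$ is large. Then $\tau_j\ge e^{-R^7}$ for $j\le j_*$. Choose $C_1$ so that $\theta_k\le e^{-2R^7}$.

Let $S_j=\{v:\|X_v\|\ge\tau_j\}$. The rows of $X$ have norm at most one and their squared norms sum to $k$, so $|S_0|\ge k/2$. We claim that
\begin{equation}\label{grow}
j<j_*\ \text{ and }\ |S_j|\le qn\quad\Longrightarrow\quad|S_{j+1}|\ge(1+1/R)|S_j| .
\end{equation}
Since $(1+1/R)^{j_*}k/2\ge e^\lambda k/2>n$, the claim gives $|S_j|>qn$ for some $j\le j_*$, which proves the theorem.

Suppose that \eqref{grow} fails. Write $S=S_j$ and $s=|S|\in[k/2,qn]$. Then $\lambda\ge h(s)$ and $\lambda^2\ge8/\beta$.

\emph{Step 1: the exceptional vertices.} Let $Z$ be the union of
\[
S_{j+1}\setminus S,\qquad\{v:\deg v>R\},\qquad\{v:\|(MX)_v\|>e^{-R^7}\}.
\]
The first set has at most $s/R$ elements by assumption. By (G1), the second has at most $en\,e^{-R/C_0}=\frac k2e^{\lambda-R/C_0}\le s/R$ elements. The third has at most $ke^{-2R^7}\le s/R$ elements, because $\|MX\|_{\rm HS}^2\le k\theta_k^2$. Let $\bar Z$ consist of $Z$ and all its neighbours. By (G1) again, for large $R_0$,
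\begin{equation}\label{Z}
|\bar Z|\le\frac{3s}R\big(1+C_0(\lambda+\log R)\big)\le\frac s{2\lambda^2}.
\end{equation}
If $v\notin\bar Z$, then $\deg v\le R$ and $\|(MX)_v\|\le\tau_{j+1}$. Moreover, if $u\notin S$ equals $v$ or is adjacent to $v$, then $\|X_u\|<\tau_{j+1}$.

\emph{Step 2: $H[S]$ has few components.} Suppose that a component $\mathcal C$ of $H[S]$ has at most $R$ vertices and avoids $\bar Z$. Let $M_{\mathcal C}$ be the principal submatrix of $M$ on $\mathcal C$, and let $X_{\mathcal C}$ consist of the corresponding rows of $X$. By Step 1, every row of $M_{\mathcal C}X_{\mathcal C}$ has norm at most $(1+\Lambda R)\tau_{j+1}$.

In each row of $M_{\mathcal C}$, viewed as a matrix of polynomials in $z$, the absolute values of the coefficients sum to at most $2R+2$. So $\det M_{\mathcal C}\in\mathcal P_R$. By \eqref{dioph} and Cramer's rule,
\[
\tau_j\le R\,\big((2R+2)\Lambda^2\big)^R\,e^{\Lambda R^4}(1+\Lambda R)\,\tau_{j+1}.
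\]
This is false for large $R_0$, since $\tau_{j+1}=e^{-R^5}\tau_j$. Hence $H[S]$ has at most $s/R+|\bar Z|\le s/\lambda^2$ components, and so does $G[S]$. By (G3) and $G[V']\subset H$, at least $\beta s$ edges of $H$ leave $S$.

\emph{Step 3: few vertices have a unique neighbour in $S$.} Suppose that $v\notin S\cup\bar Z$ has exactly one neighbour $u$ in $S$. From the identity
\[
(MX)_v=(z^2-1+\deg v)X_v-z\sum_{u'\sim v}X_{u'}
\]
and Step 1 we get $\Lambda^{-1}\tau_j\le|z|\|X_u\|\le(\Lambda^2+2+R+\Lambda R)\tau_{j+1}$. This is again false for large $R_0$. By \eqref{Z}, at most $s/(2\lambda^2)\le\beta s/2$ vertices outside $S$ have exactly one neighbour in $S$.

\emph{Step 4: a dense subgraph.} By Steps 2 and 3, at least $\beta s/2$ edges of $H$ join $S$ to outside vertices that have two or more neighbours in $S$. Let $T$ consist of $\lceil\beta s/4\rceil$ of these vertices, or of all of them if there are fewer. In either case $|T|\le s$ and $e(S,T)\ge|T|+\beta s/4$. Step 2 also gives $e(S)\ge s-s/\lambda^2\ge s-\beta s/8$. Therefore
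\[
e(S\cup T)\ge|S\cup T|+\frac{\beta s}8\ge\Big(1+\frac\beta{16}\Big)|S\cup T| .
\]
Since $|S\cup T|\le2qn$, this contradicts (G2). This proves \eqref{grow}, and with it the theorem.
\end{proof}

\end{document}
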